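\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Massive SLE(6) and the Loewner equation\\ of diffusion fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Loewner evolution of near-critical percolation interfaces on the triangular lattice, and thus of diffusion fronts at the scale of their width. The driving function is a Brownian motion plus a drift, given by a renormalized power of the derivative of the Loewner map at the tip. This proves a precise form of a conjecture of Garban, Pete and Schramm. We also show that the equation has a unique solution in law, so that it characterizes the curve.
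\end{abstract}

\section{Introduction}

This paper is about the random curve that appears when a planar diffusion front is viewed at the scale of its own width. The curve has the local exponents of SLE(6), but a different law. We give an explicit stochastic equation for its driving function, and we prove that this equation determines it.

Diffusion fronts were introduced by Sapoval, Rosso and Gouyet \cite{SRG}, who found numerically that they are fractal, and who modelled them by percolation with a slowly varying parameter. Nolin confirmed their predictions on the triangular lattice, for this gradient percolation model \cite{N1} and then for a cloud of independent random walks \cite{N3}: at time $t$, the front has width $t^{2/7+o(1)}$ and length $t^{5/7+o(1)}$. Across a window of size $t^{2/7}$, the density varies by just the amount that makes percolation near-critical in the sense of Kesten \cite{Ke}. The front is therefore a near-critical interface, and Nolin and Werner \cite{NW} showed that the scaling limits of such interfaces are singular with respect to SLE(6). Garban, Pete and Schramm \cite{GPS1,GPS2} later constructed the near-critical scaling limit in terms of crossing events, by modifying a critical configuration at its pivotal points, and Yao \cite{Y} recently obtained it as a loop ensemble. These results do not say how the interface grows.

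The problem of describing off-critical interfaces by ``massive'' Loewner evolutions was put forward by Makarov and Smirnov \cite{MS}. For the massive loop-erased walk, a martingale observable yields a drift of Girsanov type \cite{CW}, and absolute continuity has also been obtained for the thermal perturbation of the Ising model \cite{F}. For percolation, the theorem of Nolin and Werner rules out a drift of this type. In the last section of \cite{GPS2}, Garban, Pete and Schramm conjectured an equation of the form
\begin{equation}\label{conj}
dW_t=\sqrt6\,dB_t+c\,\lambda\,|d\gamma_t|^{3/4}\,|dt|^{1/2},
\end{equation}
where $\gamma$ is the curve and $\lambda$ is the near-critical parameter. Giving a meaning to the last term is part of the problem.

Let $F_t$ be the conformal map from the half-plane onto the slit domain, centered at the tip. In a time $y^2$, the curve typically moves by $y|F_t'(iy)|$. We accordingly interpret $|d\gamma_t|^{3/4}|dt|^{1/2}$ as
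\[
d\ell_t=\lim_{y\to0}\ y^{-1/4}\,|F_t'(iy)|^{3/4}\,dt ,
\]
and we prove the following.
\begin{itemize}
\item The limit $\ell$ exists for every semimartingale driving function with the quadratic variation of SLE(6) that satisfies a H\"older bound at the tip.
\item For any near-critical profile $\lambda(z)$, the interface converges to a solution of $dW_t=\sqrt6\,dB_t+c_0\lambda(\gamma(t))\,d\ell_t$. Diffusion fronts correspond to $\lambda(z)=-\re z$.
\item This equation has only one solution in law, in the class just described.
\end{itemize}

The proof rests on an It\^o formula for near-critical crossing probabilities, valid along any curve of this class. Its source is that a site close to the tip acts on a crossing probability in the same way as a small shift of the driving function. Read in one direction, the formula identifies the drift of the interface. Read in the other, it shows that every solution has the exit distributions of percolation, and these determine the law by an argument of Smirnov \cite{Sm,CN}. Our construction of $\ell$ is modelled on the construction of the natural parametrization of SLE by Lawler and Sheffield \cite{LS}, with another of the one-point martingales of \cite{RS}.

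\section{Setting and statement of the results}

\subsection{The model and its Loewner chain}

We consider site percolation on the triangular lattice of mesh $\delta$, with sites drawn as hexagons. Let $\alpha_4(r,r')$ be the critical probability of four alternating arms across an annulus of radii $r<r'$, and put
\[
q_\delta=\delta^2/\alpha_4(\delta,1)=\delta^{3/4+o(1)}.
\]
A \emph{mass} is a measurable function $\nu$ on the plane with $|\nu|\le\Lambda$ that vanishes outside the disc $B(0,R)$. The numbers $\Lambda$ and $R$ are arbitrary but fixed, and constants may depend on them. Under $\PP^\nu_\delta$, the hexagons are independent, and each is occupied with probability $1/2+q_\delta\bar\nu$, where $\bar\nu$ is the mean of $\nu$ on it.

In the upper half-plane $\HH$, declare the hexagons along the negative axis occupied and those along the positive axis vacant. The \emph{exploration path} is the interface from $0$ to $\infty$. It has occupied sites on its left.

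For a continuous function $W$, let $g_t$ solve Loewner's equation $\partial_tg_t=2/(g_t-W_t)$ with $g_0(z)=z$. We write
\[
Z_t=X_t+iY_t=g_t(z)-W_t,\qquad F_t(w)=g_t^{-1}(W_t+w),
\]
and
\begin{equation}
m_t(y)=\big(y|F_t'(iy)|\big)^{3/4},\qquad \ell^y_t=\frac1y\int_0^t m_s(y)\,ds .
\end{equation}
We call a process $W$ \emph{regular} if it is a continuous semimartingale with $W_0=0$ and $\langle W\rangle_t=6t$, and if almost surely, for each $T$, there are $K,\beta>0$ such that
\begin{equation}\label{tip}
m_t(y)\le Ky^\beta\qquad\text{for all }t\le T,\ y\le1 .
\end{equation}
The chain is then generated by the continuous curve $\gamma(t)=\lim_{y\to0}F_t(iy)$, and $\sqrt6B$ is an example \cite{RS}.

\subsection{Main ingredients}

\subsubsection*{Distortion estimates}

Given a conformal map $F$ from $\HH$ onto a domain $U$, we describe subsets of $U$ by their preimages, and call this the \emph{$F$-picture}. We write $\BB_s$ for the half-disc $\{w\in\HH:|w|<s\}$. The \emph{box} of $w$ is the disc of radius $\frac12\im w$ around $w$. Put $m(w)=(\im w\,|F'(w)|)^{3/4}$, and $m(s)=m(is)$ for $s>0$. By Koebe's theorems, $m(w)^{4/3}\asymp\operatorname{dist}(F(w),\partial U)$, and $m$ changes by at most a factor $e^{3d/2}$ over a hyperbolic distance $d$.

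For $f$ univalent in the unit disc and $p>2/5$, the mean of $|f'|^p$ on the circle of radius $r$ is at most $C_p|f'(0)|^p(1-r)^{1-3p}$ \cite{FM}. With $p=3/4$, this gives for $u\le4s$
\begin{equation}\label{means}
\int_{-4s}^{4s}|F'(x+iu)|^{3/4}\,dx\le Cs\,(s/u)^{5/4}\,|F'(is)|^{3/4}.
\end{equation}
Integrating in $u$, we obtain
\begin{equation}\label{area}
\int_{\BB_{4s}}|F'(w)|^{3/4}(\im w)^{1/2}\,d^2w\le Cs^{7/4}m(s),
\end{equation}
and the bound gains a factor $(u/s)^{1/4}$ if the integral is restricted to $\im w\le u$.

\subsubsection*{Crossing estimates}

A \emph{quad} is a simply connected domain with four marked prime ends $x_1,\dots,x_4$ in counterclockwise order. It is \emph{crossed} if an occupied path joins the arcs $(x_4x_1)$ and $(x_2x_3)$. Quads converge in the Carath\'eodory sense. The Russo--Seymour--Welsh estimates hold uniformly in $\delta$ and in the mass \cite{Ke,N2}, and they have the following standard consequences, with the same uniformity.

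\begin{enumerate}[(F1)]
\item (\cite{KS}, in particular Theorem 1.5 and Section 3.5.) Consider the exploration path of any simply connected discrete domain, in any picture where it runs from $0$ to $\infty$, and its Loewner chain in that picture.
\begin{enumerate}[(a)]
\item The paths and their driving functions are tight in the capacity parametrization, and any limit path is driven by the limit function. Moreover $\max_{s\le t}|W_s|/\sqrt t$ has uniformly exponential tails.
\item The path hits $B(x,\rho)$, for real $x$, with probability at most $C(\rho/|x|)^c$.
\item For each $A$, $\sup\{m_t(y):t\ge0,\ |F_t(iy)|\le A\}\to0$ in probability as $y\to0$.
\end{enumerate}
By the Markov property, all this also applies after a stopping time.

\item (The lowest crossing argument, see \cite[Lemma A.1]{SS} and \cite{KS}.) For each $\eta>0$ there is $\eps>0$ as follows. Let $\psi$ map the unit disc $\mathbb D$ conformally onto a discrete quad, with marks at mutual distances at least $\eta$ on the circle. If $\delta/|\psi'(0)|$ is small enough, the crossing events of this quad and of $\psi((1-\eps)\mathbb D)$, with marks moved radially, differ with probability at most $\eta$. If the modulus of a quad degenerates, its crossing probability tends to $0$ or $1$ accordingly.
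\end{enumerate}
We also use the conformal invariance of the critical model.
\begin{enumerate}[(F1)]\setcounter{enumi}{2}
\item (\cite{Sm,CN,SW}.) For $\nu=0$, crossing probabilities converge along convergent quads to Cardy's function $\cC$. In $\HH$, it satisfies
\[
\partial_{x_1}\cC=c\prod_{2\le j<k}|x_j-x_k|^{1/3}\prod_{j\ge2}|x_1-x_j|^{-2/3}.
\]
Cardy's formula and (F1) together imply that exploration paths converge to SLE(6). From this convergence, the probability that $j\le3$ arms of alternating types cross a half-annulus of radii $u<s$ is asymptotically at most $C(u/s)^{j(j+1)/6}$.
\end{enumerate}

\subsubsection*{Pivotal sites}

\begin{enumerate}[(F1)]\setcounter{enumi}{3}
\item The function $\alpha_4$ is quasi-multiplicative with exponent $5/4$ \cite{Ke,SW}, and $\alpha_4(\delta,\rho)/\alpha_4(\delta,1)\to\rho^{-5/4}$ \cite{GPS1}. Couple all masses through independent uniform labels, and let $\omega^\pm$ be the configurations with masses $\pm\Lambda\mathbf 1_{B(0,R)}$. For bounded $r'$, the probability that \emph{some} configuration between $\omega^-$ and $\omega^+$ has four alternating arms across a given annulus of radii $r<r'$ is at most $C\alpha_4(r,r')$ \cite[Section 8]{GPS2}.

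\item (\cite{GPS1}.) For $\nu=0$ and a piecewise smooth quad, $q_\delta$ times the expected counting measure of pivotal sites converges in the interior. The limit is non-zero, and conformally covariant with exponent $3/4$.
\end{enumerate}

\subsection{Statement of the results}

\begin{theorem}\label{clock}
Let $W$ be regular. As $y\to0$, $\ell^y$ converges in probability, uniformly on compact time intervals, to a continuous non-decreasing process $\ell$.
\end{theorem}

\begin{theorem}\label{main}
There is a constant $c_0\in(0,\infty)$ with the following property. Let $\lambda$ be a continuous function with compact support in the plane, and consider the equation
\begin{equation}\label{eq}
W_t=\sqrt6\,B_t+c_0\int_0^t\lambda(\gamma(s))\,d\ell_s ,
\end{equation}
where $B$ is a standard Brownian motion in the filtration for which $W$ is a semimartingale.
\begin{enumerate}[(i)]
\item The equation has a regular solution, and all its regular solutions have the same law.
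\item If masses $\lambda_\delta$ converge uniformly to $\lambda$, then the exploration path under $\PP_\delta^{\lambda_\delta}$ and its driving function converge in law to this solution, locally uniformly in the capacity parametrization.
\end{enumerate}
\end{theorem}

Until it leaves a half-disc, the exploration path only depends on the parameters in that half-disc. The theorem thus describes the interface for every continuous profile, such as a constant or a linear one. We return to diffusing particles in Section \ref{fronts}.

\section{Proofs}

For a regular $W$, we \emph{localize} as follows. Fix $K$ large and $\beta\le1/2$ small. Let $\tau$ be the first time at which the bound in (\ref{tip}) fails, or at which $t$, $|W_t|$ or the total variation of the drift of $W$ reaches $K$. The bound (\ref{tip}) holds on $[0,\tau]$, and $\tau\to\infty$ as $K\to\infty$ and $\beta\to0$.

\subsubsection*{Construction of $\ell$: proof of Theorem \ref{clock}}

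Introduce
\[
G(w)=\frac{(\im w)^{3/4}}{|w|},\qquad M_t(z)=|g_t'(z)|^{5/4}\,G(Z_t).
\]
Since $\langle W\rangle_t=6t$, It\^o's formula gives $dM_t=M_tX_t|Z_t|^{-2}dW_t$, with no term in $dt$.

The height $Y_t$ decreases at speed $2Y_t/|Z_t|^2$. Let $T_y=T_y(z)$ be the first time at which $Y_t\le y$. Computing the flux through the line $\im w=y$, we get for any bounded function $e$ on this line
\begin{equation}\label{flux}
\int_{0<T_y\le t}\!\!\nu(z)\,|g'_{T_y}(z)|^{5/4}e(Z_{T_y})\,d^2z
=\int_0^t\!ds\int_\RR\nu(F_s(w))\,|F_s'(w)|^{3/4}e(w)\frac{2y}{|w|^2}\,dx ,
\end{equation}
where $w=x+iy$. Write $\re w/\im w=\sinh\zeta$. For a smooth bounded function $\phi$ with bounded derivatives, let $L_t^{y,\phi}[\nu]$ be the quantity (\ref{flux}) with $e=G\,\phi(\zeta)$.

Under SLE(6) weighted by $M$, and in the time $-\log Y$, the variable $\zeta$ attached to $Z$ is the diffusion
\[
d\zeta=-\tfrac52\tanh\zeta\,ds+\sqrt3\,dB .
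\]
Its invariant law is $\mu(d\zeta)=I^{-1}(\cosh\zeta)^{-5/3}d\zeta$, where $I$ is a normalizing constant. Put $\chi(\zeta,s)=\EE_\zeta[\phi(\zeta_s)]$. The noise is additive and the drift is decreasing, so that $\chi$ and $\partial_\zeta\chi$ are bounded. As $s\to\infty$, we have $\chi\to\mu(\phi)$ and $\partial_\zeta\chi\to0$ locally uniformly.

By the backward equation for $\chi$, the process $N_t=M_t\,\chi(\zeta_t,\log(Y_t/y))$ satisfies $dN_t=\partial_WN_t\,dW_t$ up to time $T_y$, and $|\partial_WN_t|\le CM_t/|Z_t|$. We integrate against $\nu$ and apply the stochastic Fubini theorem, all integrands being bounded for fixed $y$. This gives
\begin{equation}\label{tanaka}
L_t^{y,\phi}[\nu]=\Psi_0^y-\Psi_t^y+\int_0^t\dot\Psi_s^y\,dW_s ,
\end{equation}
where $\Psi_t^y$ and $\dot\Psi^y_t$ are the integrals of $\nu N_t$ and of $\nu\,\partial_WN_t$ over $\{Y_t>y\}$.

In the $F_t$-picture, these are integrals over a bounded set, with integrands at most $C|F_t'(w)|^{3/4}G(w)/|w|$. By (\ref{area}), the shell $s\le|w|\le2s$ contributes at most $Cm_t(s)$, and its part below height $u$ at most $C(u/s)^{1/4}m_t(s)$. These bounds are summable over dyadic $s$, uniformly on $[0,\tau]$. On compact subsets of $\HH$, $\chi$ converges uniformly to $\mu(\phi)$. Hence $\Psi^y$ and $\dot\Psi^y$ converge boundedly and uniformly on $[0,\tau]$, to $\mu(\phi)$ times limits that do not depend on $\phi$. By (\ref{tanaka}), there is a continuous process $L[\nu]$ such that
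\[
L^{y,\phi}[\nu]\to\mu(\phi)L[\nu]\quad\text{in probability, uniformly on }[0,\tau].
\]

Now take $\nu=1$ on a disc that contains $F_t(\BB_2)$ for all $t\le\tau$, and $\phi\ge0$ supported in $[-\eps,\eps]$ with integral $1$. By Koebe's theorem, $L^{y,\phi}[\nu]=(2+O(\eps))\,\ell^y$, while $\mu(\phi)=(1+O(\eps))/I$. As $\eps$ is arbitrary, $\ell^y$ converges to $\ell=L[\nu]/2I$. This proves Theorem \ref{clock}. \qed

\medskip
We record two by-products. The points $F_t(w)$ with $\im w=y$ and $|\zeta|\le\eps$ converge uniformly to $\gamma(t)$, so the same comparison gives, for continuous $\lambda$,
\begin{equation}\label{Llambda}
L^{y,1}_t[\lambda]\to L_t[\lambda]=2I\int_0^t\lambda(\gamma(s))\,d\ell_s .
\end{equation}
Also, taking expectations in (\ref{tanaka}), we obtain
\begin{equation}\label{moment}
\sup_{y}\EE\big[L^{y,1}_\tau[|\nu|]\big]<\infty,\qquad\sup_{y}\EE[\ell^y_\tau]<\infty .
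\end{equation}

\subsubsection*{Near-critical crossing probabilities}

Fix an ultrafilter on the meshes that converges to $0$. Limits in $\delta$ are taken along it. For a bounded quad $Q$ with discrete approximations $Q_\delta$, define
\[
V(Q,\nu)=\lim_\delta\PP^\nu_\delta(Q_\delta\text{ is crossed}).
\]
By (F2), this does not depend on the approximations, it is continuous in $Q$, and the convergence is uniform on compact families of quads. Also by (F2), modifying $\nu$ outside a large compact subset of $Q$ has a uniformly small effect.

Let $\cP_\delta^\nu(z)$ be the probability that the hexagon containing $z$ is pivotal, multiplied by $q_\delta$ and divided by the area of the hexagon. Russo's formula reads
\begin{equation}\label{russo}
\PP_\delta^{\nu+\xi}(\text{crossed})-\PP^\nu_\delta(\text{crossed})=\int_0^1da\int\xi(z)\,\cP_\delta^{\nu+a\xi}(z)\,d^2z .
\end{equation}
By (F4), $\cP^\nu_\delta(z)$ is asymptotically at most $C\operatorname{dist}(z,\partial Q)^{-5/4}$. It follows that $V$ is jointly continuous, when masses converge almost everywhere.

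\begin{lemma}\label{small}
Consider discrete domains with meshes $\delta_n$, arbitrary masses, and pictures $F_n$ such that $|F_n'(i)|\to0$ and $\delta_n/|F_n'(i)|\to0$. In these pictures, crossing probabilities of convergent quads tend to Cardy's function, and exploration paths converge to SLE(6).
\end{lemma}

\begin{proof}
By (F2), we may delete the mass outside a compact subset of the quad at a small cost. The image of this subset has diameter, and distance to the boundary of the quad, of order $|F_n'(i)|$. By (\ref{russo}) and (F4), deleting the remaining mass costs at most $|F_n'(i)|^{3/4+o(1)}$. We conclude with (F3).
\end{proof}

\begin{lemma}\label{arms}
Let $\eps>0$ and $j\le3$. In any picture, consider a half-annulus $\{u<|w-x|<s\}$, $x\in\RR$, whose image lies in a fixed bounded set. For any mass, the probability that it is crossed by $j$ alternating arms is asymptotically at most $C(u/s)^{j(j+1)/6-\eps}$. If the mass vanishes on it, one can take $\eps=0$. In the identity picture, the bound holds for all $\delta\le u$.
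\end{lemma}

\begin{proof}
The case without mass is (F3). In general, cut the half-annulus into independent half-annuli with inner radii $uA^k$ and ratio $A$. For $A$ large, Lemma \ref{small} and (F3) provide $m_0>0$ such that each piece with $m(x+iuA^k)\le m_0$ is crossed with probability at most $A^{-j(j+1)/6+\eps}$, as soon as $\delta$ is small compared with $m(x+iuA^k)^{4/3}$. The other pieces contain disjoint boxes, whose images have area at least $cm_0^{8/3}$. Their number is therefore bounded, and we discard them. In the identity picture, the condition on $\delta$ excludes a bounded number of further pieces.
\end{proof}

We next need the critical density of pivotal sites. The function below is known in the SLE setting as a two-curve Green's function \cite{Z}. We derive it in the form that we use.

\begin{lemma}\label{density}
There is $c_*>0$ as follows. If $Q_\delta$ converges to the image of $(\HH;x_1,\dots,x_4)$ under a conformal map $\psi$, then locally uniformly in $w$,
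\begin{equation}\label{dens}
|\psi'(w)|^{5/4}\,\cP_\delta^0(\psi(w))\to c_*\,\partial_{x_1}\cC\cdot G(w-x_1)\prod_{j=2}^4\frac{|x_1-x_j|}{|w-x_j|}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $z$ is pivotal for exactly one of two nearby quads. Then $z$ has four arms to a small fixed distance $\rho$. Independently, outside $B(z,\rho)$, a macroscopic cluster comes close to a mark, or comes close to a boundary arc without touching it. This has small probability, by (F3) with $j=1$ and $j=3$. So $\cP^0_\delta$ is asymptotically equicontinuous in $(Q,z)$.

By (F5), it converges to $\operatorname{crad}(z,Q)^{-5/4}\,k(\theta_1,\dots,\theta_4)$, where $\operatorname{crad}$ is the conformal radius and the $e^{i\theta_j}$ are the marks in the disc centered at $z$. The function $k$ is bounded, continuous and non-zero. It tends to $0$ when two consecutive marks merge, by the one-arm bound.

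The probability of being pivotal is a martingale under the exploration from any mark. In the limit, this gives for each $j$, in the sense of distributions,
\[
\Big(3\partial_j^2+\sum_{l\ne j}\cot\frac{\theta_l-\theta_j}2\,\partial_l+\frac54\Big)k=0 .
\]
The sum of these equations is elliptic, of the form $\mathcal Lk=-5k$. So $k$ is an eigenfunction for the diffusion generated by $\mathcal L$ and killed at collisions. A direct computation shows that the same holds for $\Phi=\prod_{j<l}|\sin\frac{\theta_l-\theta_j}2|^{1/3}$.

The killed diffusion is irreducible, and symmetric for the measure $\Phi^2d\theta$. Its Doob transform by $\Phi$ is therefore ergodic, with finite invariant measure $\Phi^4d\theta$. The function $k/\Phi$ is invariant and square integrable for it, hence constant. Finally, in $\HH$ we have $|\sin\frac{\theta_l-\theta_j}2|=\im w\,|x_l-x_j|/(|w-x_j||w-x_l|)$, which gives (\ref{dens}).
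\end{proof}

\subsubsection*{Expansion at the tip}

In this part, we work in a picture $F$ with a quad $\Omega\subset\HH$ that contains $\BB_1$, such that $F(\Omega)$ lies in a fixed bounded set. The mark $x_1$ is $0$, and the arcs $(x_4x_1)$ and $(x_1x_2)$ are real segments of length at least $1$. We denote the rest of the boundary by $J$. We write $V(\nu)=V(F(\Omega),\nu)$ and $\hat\cP^\nu(w)=|F'(w)|^{5/4}\cP^\nu_\delta(F(w))$. Estimates on $\hat\cP$ are meant in the limit $\delta\to0$, locally uniformly in $w$. We let $\nu_s$ be the mass $\nu$ deleted on $\BB_s$.

We use the following observation repeatedly. Suppose that the state of some region can affect the crossing event, for some choice of the states in a few other regions. Consider an annulus around it that avoids these other regions and $J$. If the annulus does not meet or surround $x_1$, at least four interfaces cross it. If it is centered at $x_1$, at least three do. This gives four arms around a site, three arms around a real point away from the marks, and two arms around $0$. Disjoint annuli are independent, and four arms in the box of $w$ contribute a factor $C(\im w)^{-5/4}$ to $\hat\cP(w)$.

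\begin{lemma}\label{free}
Let $\eps>0$, and suppose that $\nu$ vanishes on $\BB_r$, with $r\le1/4$. There is a number $D(\nu)\in[0,Cr^{-\eps}]$ such that, for $h\le cr$ and $E=r^{1-\eps}(h/r)^{3/2}$, the following holds.
\begin{enumerate}[(a)]
\item Remove from $\Omega$ a hull $H\subset\overline{\BB}_h$, possibly empty, and move $x_1$ to a prime end of $\HH\setminus H$ in $\overline\BB_h$. Let $\Delta$ be the image of this prime end under the hydrodynamically normalized map $g_H$. Then $V(\nu)$ changes by $D(\nu)\Delta+O(E)$.
\item For $w\in\BB_h$, we have $\hat\cP^\nu(w)=c_*D(\nu)G(w)+O\big((\im w)^{-5/4}E\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho=\sqrt{hr}$. Reveal all sites outside $\BB_r$. Then follow every interface that enters $\BB_r$, until it leaves again or reaches $\BB_\rho$. Let $n$ be the number of interfaces that reach $\BB_\rho$, which is odd. The unexplored component $\Omega'\supset\BB_\rho$ carries no mass, and its boundary condition changes only at $0$ and at the $n$ tips. The crossing event is already decided if $n=1$. It is also decided unless two arms join $\BB_r$ to $\partial\BB_1$, which has probability at most $Cr^{1-\eps}$.

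The case where $n\ge5$ and the event is undecided has probability at most $Cr^{1-\eps}(\rho/r)^2$. In this case, the modifications in (a) and (b) matter only if two arms join $\BB_{2h}$ to $\partial\BB_\rho$, which has conditional probability at most $Ch/\rho$. The total is $O(E)$ in (a), and $O((\im w)^{-5/4}E)$ in (b).

The case where $n=3$ and the event is undecided has probability at most $Cr^{1-\eps}\rho/r$. By monotonicity, the event is then the crossing of the quad $\Omega'$, which is critical. Map $\Omega'$ onto $\HH$ by $\psi$, with $\psi(0)=0$, $\psi'(0)=1$ and the third mark sent to $\infty$. By reflection, $\psi$ is univalent on $B(0,\rho)$, so the two other marks are at distance at least $\rho/4$ from $0$. Hence the derivative $D'=\partial_{x_1}\cC$ is $O(1/\rho)$, as are the derivatives in these two marks, and the second derivatives are $O(1/\rho^2)$.

In (a), these two marks move by $O(h^2/\rho)$. The map $g_{\psi(H)}\circ\psi\circ g_H^{-1}$ differs from $\psi$ by $O(h^2/\rho)$ on the circle of radius $\rho/2$, hence also inside it. So the first mark moves to $\Delta+O(h^2/\rho)$, and Cardy's function changes by $D'\Delta+O(h^2/\rho^2)$. In (b), Lemma \ref{density} gives the conditional value
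\[
c_*D'G(w)\big(1+O(h/\rho)\big)=c_*D'G(w)+O\big((\im w)^{-5/4}h^2/\rho^2\big).
\]
The convergence in $\delta$ is uniform in $\Omega'$ by compactness. (If two of the three tips merge, both $D'$ and the discrete effects tend to $0$.) The error terms again add up to the stated bounds.

We have obtained (a) and (b) with $D(\nu)$ replaced by the limit $D_h$ of the expectation of $D'$ on this last case. Comparing $h$ and $h/2$ on the shift $H=\emptyset$, $\Delta=h/2$ gives $|D_h-D_{h/2}|\le CE/h$. Thus $D_h$ converges to the right derivative $D(\nu)$ of $V$ in $x_1$, with $|D_h-D(\nu)|\le CE/h$. Since $G(w)\le h(\im w)^{-5/4}$ on $\BB_h$, the lemma follows.
\end{proof}

We now restore the mass near the tip.

\begin{lemma}\label{massive}
Suppose that $m(s)\le Ks^\beta$ for $s\le1$, with $\beta\le1/2$. Put $\kappa=\beta/50$ and $\eps=\kappa/10$.
\begin{enumerate}[(i)]
\item For every mass, $D(\nu)=\lim_{r\to0}D(\nu_r)$ exists, and $|D(\nu)-D(\nu_r)|\le CKr^{\beta-\eps}$ for $r\le1/8$, with $C$ independent of $K$. For fixed $K$ and $\beta$, $D$ is bounded, and jointly continuous in $F$, $\Omega$ and $\nu$.
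\item Suppose that $\nu$ vanishes below height $y/2$. Let $w$ be at a fixed positive distance from $J$, with $|w|$ bounded and $y/2\le\im w\le y$. For small $y$, we have $|\hat\cP^\nu(w)-c_*D(\nu)G(w)|\le Ce_y(w)$, where
\[
e_y(w)=\begin{cases}y^{-1/4+\beta/3}&\text{if }|w|\le y^{1-\kappa},\\ y^{1/2}|w|^{-3/4-\eps}&\text{otherwise.}\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider the increment of $V$ when $x_1$ is shifted by $h\ll s$. We compare its values for $\nu_s$ and $\nu_{s'}$, where $s\le s'\le2s$. By the continuity of $V$, we may assume that $\nu$ vanishes near the real line. In Russo's formula for the increment, a site $w'$ of the shell $s\le|w'|\le2s$ contributes only if there are
\begin{itemize}
\item two arms from $\BB_h$ to $\partial\BB_{s/2}$, in a region without mass,
\item four arms in the box of $w'$, and three arms around $\re w'$ from radius $2\im w'$ to radius $s/4$,
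\item two arms from $\BB_{4s}$ to $\partial\BB_1$.
\end{itemize}
We use Lemma \ref{arms}, with the exponent $7/4$ for three arms. By (\ref{area}), the second item integrates over the shell to at most
\[
C\int_{\BB_{2s}}|F'(w')|^{3/4}(\im w')^{-5/4}\Big(\frac{\im w'}s\Big)^{7/4}d^2w'\le Cm(s).
\]
So the two increments differ by at most
\begin{equation}\label{shell}
C\,(h/s)\,m(s)\,s^{1-\eps}\le CKh\,s^{\beta-\eps}.
\end{equation}
Dividing by $h$, letting $h\to0$ and summing over dyadic $s$ gives the first assertion. For fixed $r$, Lemma \ref{free}(a) shows that $D(\nu_r)$ is a uniform limit of difference quotients of $V$. It is thus bounded and continuous, and so is $D(\nu)$.

(ii) Suppose first that $|w|>y^{1-\kappa}$. The four arms in the box, the three arms up to scale $|w|$ and the two arms beyond give
\[
\hat\cP^\nu(w)\le Cy^{-5/4}(y/|w|)^{7/4}|w|^{1-\eps}=Ce_y(w).
\]
Since also $G(w)\le Ce_y(w)$, this case is done.

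Now let $|w|\le h=y^{1-\kappa}$, and put $r=\sqrt y$. We delete the mass on $\BB_r$ from the inside out, applying Russo's formula to the probability that $w$ is pivotal.

We start with $\BB_{4h}$. The mass there lives on a set of hyperbolic area $O(y^{-\kappa})$, on which $m\le Cy^{-3\kappa}m(y)$. A site $w'$ contributes only if $w$ and $w'$ both have four arms, and two arms join $\BB_{8h}$ to $\partial\BB_1$. The sum over $w'$ in a set of bounded hyperbolic diameter gives a factor $Cm(w')$. For $w'$ close to $w$, this uses the following consequence of (F4), where $z=F(w)$ and $\rho\asymp m(w)^{4/3}$:
\[
q_\delta\sum_{z'\in B(z,\rho)}\alpha_4(\delta,|z-z'|)^2\,\alpha_4(|z-z'|,\rho)\le C\rho^{3/4}\alpha_4(\delta,\rho)\qquad\text{for small }\delta.
\]
So this first deletion changes $\hat\cP(w)$ by at most $Cy^{-5/4}\,y^{\beta-4\kappa}\,h^{1-\eps}$.

Each further shell, at a scale $s\in[4h,r]$, is treated as in (\ref{shell}), with an extra factor $y^{-5/4}$ for the box of $w$. Together, these shells change $\hat\cP(w)$ by at most $Cy^{-5/4}h\,r^{\beta-\eps}$.

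We can now apply Lemma \ref{free}(b) to $\nu_r$, with an error $Cy^{-5/4}r^{1-\eps}(h/r)^{3/2}$. Replacing $D(\nu_r)$ by $D(\nu)$ costs $Cy^{-1/4}r^{\beta-\eps}$. With our choice of $\kappa$ and $\eps$, each of these four errors is $O(y^{-1/4+\beta/3})$.
\end{proof}

\subsubsection*{An It\^o formula for crossing probabilities}

Set $c_0=2Ic_*$. Let $W$ be regular, and let $\sigma$ be a bounded stopping time. In the $F_\sigma$-picture, take a piecewise smooth crosscut $J$ of $\HH$ from $x_2>0$ to $x_4<0$, and a point $x_3$ on it. Together with $x_1=0$, this defines a bounded quad. Let $\sigma_J$ be the time at which the curve hits $J$. For $\sigma\le t<\sigma_J$, let $Q_t$ be this quad slit by the curve, with $x_1$ moved to the tip. We write $D(Q_t,\nu)$ for the derivative of Lemma \ref{massive} in the $F_t$-picture. (The lemma applies after a dilation of the picture.)

\begin{proposition}\label{ito}
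For every continuous mass $\lambda$, and $\sigma\le t<\sigma_J$,
\begin{equation}\label{itoeq}
V(Q_t,\lambda)=V(Q_\sigma,\lambda)+\int_\sigma^tD(Q_s,\lambda)\big(dW_s-c_0\lambda(\gamma(s))\,d\ell_s\big).
\end{equation}
\end{proposition}

\begin{proof}
We localize, and we also stop when the curve comes within a fixed distance of $J$ in the $F_\sigma$-picture. Let $\tilde\lambda$ be $\lambda$ deleted on a smaller neighborhood of $J$. By localizing further, we may assume that in the $F_t$-picture, for $t\le\tau$, this neighborhood stays at a fixed positive distance from $0$, and the support of $\tilde\lambda$ stays at a fixed positive distance from $J$.

\emph{Step 1: a mass away from the curve.} Suppose that at a time $t_0$, a mass $\nu$ known at that time vanishes below height $y$. Since $Y^2$ decreases at speed at most $4$, it vanishes below height $y/2$ until time $t_0+y^2/8$. We claim that on this interval,
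\begin{equation}\label{fixed}
V(Q_t,\nu)=V(Q_{t_0},\nu)+\int_{t_0}^tD(Q_s,\nu)\,dW_s .
\end{equation}

Assume first that $W$ evolves as $\sqrt6B$ after $t_0$. Under $\PP^\nu_\delta$, the crossing probability of the slit quad is a martingale. The exploration only meets critical sites during this interval, so it converges to SLE(6). Hence $V(Q_t,\nu)$ is a continuous martingale. Over a time step $\Delta t$, the hull grows inside a half-disc of radius $h\le C(\sqrt{\Delta t}+\operatorname{osc}W)$. By Lemma \ref{free}(a), the increment of $V$ is $D\,\Delta W+O(h^{3/2})$. Along finer and finer subdivisions, $\sum h^3\to0$. So the difference between the two sides of (\ref{fixed}) is a continuous martingale with zero quadratic variation, and it vanishes.

By Girsanov's theorem, (\ref{fixed}) also holds when $W$ has a bounded drift rate. For a general $W=\sqrt6B+A$, replace $A$ after $t_0$ by its moving average over the last $1/n$ units of time. These averages are adapted and Lipschitz, and they converge uniformly to $A$ with bounded total variation. Both $V(Q_t,\nu)$ and $D(Q_t,\nu)$ are continuous functionals of the driving function, by Lemma \ref{free}(a). So (\ref{fixed}) passes to the limit.

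\emph{Step 2: deleting the mass when it reaches height $y$.} Put $\nu^y_t=\tilde\lambda\,\mathbf 1_{\{Y_t>y\}}$. Take a subdivision $(t_k)$ starting at $\sigma$, with mesh at most $y^2/8$, and keep the mass $\nu^y_{t_k}$ during $[t_k,t_{k+1}]$. Step 1 gives the evolution of $V$ between the updates. At time $t_{k+1}$, we delete the mass of the points with $t_k<T_y\le t_{k+1}$, which lie between the heights $y/2$ and $y$. The effect of this deletion is given by (\ref{russo}) and Lemma \ref{massive}(ii).

All the masses involved agree with $\tilde\lambda$ above height $y$. By Lemma \ref{massive}(i), their derivatives $D$ differ from $\tilde D_t=D(Q_t,\tilde\lambda)$ by $o(1)$ as $y\to0$, uniformly in $t$. Letting the mesh tend to $0$ and using (\ref{flux}), we obtain
\begin{equation}\label{cut}
V(Q_t,\nu^y_t)-V(Q_\sigma,\nu^y_\sigma)=\int_\sigma^tD(Q_s,\nu^y_s)\,dW_s-c_*\int_\sigma^t\tilde D_s\,dL_s^{y,1}[\tilde\lambda]+\mathcal E_t,
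\end{equation}
where, with $w=x+iy$ ranging over a bounded segment,
\[
|\mathcal E_t|\le o(1)\,L_\tau^{y,1}[|\lambda|]+C\int_0^\tau ds\int|F_s'(w)|^{3/4}e_y(w)\frac{2y}{|w|^2}\,dx .
\]

\emph{Step 3: letting $y\to0$.} For $|w|\le y^{1-\kappa}$, Koebe's theorem gives $|F_s'(w)|^{3/4}\le Cy^{-3\kappa}|F_s'(iy)|^{3/4}$. On the rest of the segment, we apply (\ref{means}) at each dyadic scale $\rho$. The double integral is then at most
\[
Cy^{\beta/4}\,\ell_\tau^y+C\sum_{\rho\ge y^{1-\kappa}}(y/\rho)^{1/4}\rho^{-\eps}\,\ell^\rho_\tau .
\]
By (\ref{moment}), its expectation is $O(y^{\beta/4}+y^{\kappa/4-\eps})$. Hence $\mathcal E\to0$ in probability.

The left side of (\ref{cut}) and the stochastic integral converge, by the continuity of $V$ and $D$. The function $\lambda-\tilde\lambda$ stays away from the tip, so its flux is $O(y^{1/2})$ by (\ref{means}). By (\ref{Llambda}), the increments of $L^{y,1}[\tilde\lambda]$ thus converge uniformly to those of $2I\int\lambda(\gamma)\,d\ell$. Their total variations are tight by (\ref{moment}), and $\tilde D$ is continuous, so the second integral converges as well.

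This proves (\ref{itoeq}) with $\tilde\lambda$ in place of $\lambda$ in the arguments of $V$ and $D$. We finally shrink the neighborhood of $J$, use continuity once more, and remove the localization.
\end{proof}

\subsubsection*{Scaling limits of the interface are regular}

\begin{lemma}\label{regular}
In the setting of Theorem \ref{main}(ii), every subsequential limit $W$ of the driving functions is regular in its own filtration.
\end{lemma}

\begin{proof}
\emph{The bound at the tip.} We work with the discrete paths, uniformly in $\delta$. For a point $z$, let $S_t=Y_t/|Z_t|$ and $\Upsilon_t=Y_t/|g_t'(z)|$. The latter is half the conformal radius, and it decreases. We first prove two estimates after an arbitrary stopping time, which we relabel as time $0$. We use the picture in which $|z|=1$, and write $z=x+iu$, so that $S_0=u$.

If the path avoids $B(x,\rho)$, with $\rho>2u$, then $S_t\le Cu/\rho$ at all times, by a harmonic measure estimate. So (F1b) gives
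\begin{equation}\label{up}
\PP\big(\sup\nolimits_tS_t\ge AS_0\big)\le CA^{-c}.
\end{equation}
Next, we claim that for each $\eta>0$, uniformly,
\begin{equation}\label{stay}
\PP\big(\exists t:\ Y_t\le e^{-N}Y_0,\ S_t\ge\eta S_0,\ \Upsilon_t\ge\Upsilon_0/e\big)\to0\quad\text{as }N\to\infty .
\end{equation}
Fix a small $\rho$. If $u\ge\rho/2$, put $z'=z$. Otherwise, put $z'=x+i\rho/2$, and assume that the path avoids $B(x,\rho)$, at a cost $C\rho^c$. In this second case, Koebe's theorem on $B(x,\rho)$ shows that on the event in (\ref{stay}),
\[
g_t'(x)\le Ce^{-N},\qquad Y_t(z')\asymp\rho\,g_t'(x),\qquad|Z_t(z')|\le Cg_t'(x)/\eta .
\]
In both cases, $z'$ has height $y\le Ce^{-N}$, with $S_t(z')\ge c\rho\eta$ and $\Upsilon_t(z')\ge c\rho$. It is thus within bounded hyperbolic distance of $F_t(iy)$. So $|F_t(iy)|$ is bounded above and $m_t(y)$ is bounded below, in terms of $\rho$ and $\eta$. Now (\ref{stay}) follows from (F1c).

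We go back to the original half-plane. Let $\tau_k$ be the time at which $Y=e^{-kN}\im z$. Put $\Phi_k=S_{\tau_k}^{c/2}$, with $c$ as in (\ref{up}), and $\Phi_k=0$ if $\tau_k=\infty$. By (\ref{up}), the ratios $\Phi_{k+1}/\Phi_k$ are uniformly integrable given the past, with means at most some $C_1\ge1$. Call a step \emph{slow} if $\Upsilon$ decreases by less than a factor $e$ during it. By (\ref{stay}), the conditional mean of the ratio restricted to a slow step is at most $p$, where $p\to0$ as $N\to\infty$. For $N$ large enough,
\[
\EE[\Phi_k;\ \text{at least half of the first $k$ steps are slow}]\le2^kC_1^kp^{k/2}\le e^{-2k}.
\]
Using (\ref{up}) again, the probability that $S_t\ge1/2$ and $\Upsilon_t\ge e^{-k/2}\im z$ at some time $t\ge\tau_k$ is at most $Ce^{-2k}$.

With high probability, the points $F_t(iy)$ with $t\le T$ and $y\le1$ lie in a fixed disc. We take a union bound over the $O(e^k)$ points of a grid of spacing $e^{-k/2}$ in this disc. Suppose that $y\le e^{-(N+1)k}$ and $y|F_t'(iy)|\ge C_2e^{-k/2}$, with $C_2$ large. Then the grid point nearest to $F_t(iy)$ satisfies the above event, by Koebe's theorem. This has probability $O(e^{-k})$, which is summable. So (\ref{tip}) holds with $\beta=3/(8(N+1))$ and a constant $K$ that is tight in $\delta$, and it passes to the limit.

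\emph{The semimartingale property.} Consider the quad $(\HH;0,R',\infty,-R')$ with $R'>2R$. Let $\cC_n$ be the \emph{critical} crossing probability of this quad, given the first $n$ explored hexagons $z_1,\dots,z_n$. Its conditional drift at the next step is at most $\Lambda q_\delta$ times the critical conditional probability that $z_{n+1}$ is pivotal, in absolute value. It vanishes if $z_{n+1}$ does not meet $B(0,R)$.

In the coupling of (F4), the configuration that is near-critical on $z_1,\dots,z_n$ and critical elsewhere lies between $\omega^-$ and $\omega^+$. A pivotal site $z$ for it has four arms to distance $\frac12\im z$. In addition, there is an occupied arm of $\omega^+$ in $\HH$ from distance $2\im z$ to distance $R$. By (F4) and Lemma \ref{arms} with $j=1$, the expected total variation of the drift is at most
\[
C\int_{\BB_R}(\im z)^{-5/4-\eps}\,(\im z)^{1/3-\eps}\,d^2z<\infty .
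\]
This bound passes to the limit. So the continuous process $\cC(W_t,g_t(R'),\infty,g_t(-R'))$, stopped before the hull approaches $\pm R'$, is a quasimartingale, hence a semimartingale. Since $W_t$ is a smooth function of this process and of $g_t(\pm R')$, and $R'$ is arbitrary, $W$ is a semimartingale.

\emph{The quadratic variation.} Cut time into steps of length $h^2$. At the start of a step, on the event $m_t(h)\le Kh^\beta$, we apply Lemma \ref{small} in the picture $w\mapsto F_t(hw)$. With the tail bound in (F1a), it shows that the conditional mean of $(\Delta W)^2$ is $6h^2+o(h^2)$, uniformly as $\delta\to0$ and then $h\to0$. The conditional variance of $(\Delta W)^2$ is $O(h^4)$. Hence the sum of the squared increments of the limit $W$ up to time $t$ tends to $6t$ in probability.
\end{proof}

\subsubsection*{Proof of Theorem \ref{main}}

\emph{Every limit solves the equation.} Let $W$ be a limit along a subsequence, which exists by (F1a). Define $V$ with an ultrafilter carried by this subsequence. In the discrete model, the crossing probability of a slit quad is a bounded martingale. By the continuity properties of $V$, the process $V(Q_t,\lambda)$ is therefore a martingale on $[\sigma,\sigma_J)$, for each deterministic $\sigma$ and each $J$.

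By Lemma \ref{regular}, we can write $W=\sqrt6B+A$ and apply Proposition \ref{ito}. The finite variation part of (\ref{itoeq}) must vanish, so that
\begin{equation}\label{zero}
D(Q_t,\lambda)\big(dA_t-c_0\lambda(\gamma(t))\,d\ell_t\big)=0\quad\text{on }[\sigma,\sigma_J).
\end{equation}
Almost surely, this holds for all rational $\sigma$ and all semicircles $J$ of rational radius $s$, with $x_3=is$.

We check that near each time $t>0$, one of these quads has $D>0$. Consider the quad $(\BB_1;0,1,i,-1)$ in the picture $w\mapsto F_t(sw)$. Lemma \ref{massive}(i) applies with $Ks^\beta$ in place of $K$, so $D(\lambda)-D(\lambda_{1/8})\to0$ as $s\to0$. By Lemmas \ref{small} and \ref{free}(a), $D(\lambda_{1/8})$ tends to the derivative of Cardy's function, which is positive. Thus $D(\lambda)>0$ for some rational $s$. By continuity, if $\sigma<t$ is rational and close to $t$, the quad of radius $s$ started at $\sigma$ has $D>0$ on a neighborhood of $t$. Now (\ref{zero}) gives $A=c_0\int\lambda(\gamma)\,d\ell$, which is (\ref{eq}).

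\emph{Uniqueness.} Fix the ultrafilter once and for all, and let $W$ be any regular solution of (\ref{eq}). By Proposition \ref{ito}, $V(Q_t,\lambda)$ is a bounded local martingale on $[\sigma,\sigma_J)$, for every bounded stopping time $\sigma$ and every $J$. As $t\uparrow\sigma_J$, the modulus of $Q_t$ degenerates unless the curve hits $J$ at $x_3$. By (F2), $V(Q_t,\lambda)$ tends to $1$ if the hitting point is in $[x_2,x_3)$, and to $0$ if it is in $(x_3,x_4]$. Hence
\[
\PP\big(\text{hit }J\text{ in }[x_2,x_3)\,\big|\,\mathcal F_\sigma\big)\le V(Q_\sigma,\lambda)\le\PP\big(\text{hit }J\text{ in }[x_2,x_3]\,\big|\,\mathcal F_\sigma\big).
\]
Since $V$ is continuous in $x_3$, the conditional law of the hitting point is a function of the map $F_\sigma$. This function is the same for all solutions.

We conclude as in \cite{Sm,CN}. Let $H$ be the hull grown in the $F_\sigma$-picture until the curve leaves $\BB_h$. Remove from $\BB_h$ a region on the left and a region on the right, each cut off by a polygonal arc from the real line to the semicircle. The hull $H$ avoids both regions exactly when the curve leaves the remaining domain through the remaining arc of the semicircle. The conditional probability of this event has just been determined. These events form a $\pi$-system that generates the $\sigma$-field of $H$ and its tip.

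Let $\sigma_0=0$, and let $\sigma_{k+1}$ be the exit time from $\BB_h$ in the $F_{\sigma_k}$-picture, so that $\sigma_{k+1}\le\sigma_k+h^2$. By induction, the law of the sequence $(\sigma_k,W_{\sigma_k},F_{\sigma_k})_k$ is the same for all solutions. We have $\sigma_k\to\infty$ by the continuity of $W$, and $W$ varies by $O(h)$ during each step. Letting $h\to0$ shows that the law of $W$ is unique.

This proves (i). All subsequential limits therefore coincide, and (ii) follows from (F1a). \qed

\begin{remark}
Where $\lambda$ is a non-zero constant, the drift is monotone. By \cite{NW} it cannot be a shift of Girsanov type, and in particular $\ell$ is not identically zero. The constant $c_0$ is explicit except for the factor $c_*$, which depends on the normalization of $q_\delta$.
\end{remark}

\begin{remark}
We have proved uniqueness in law among regular solutions. We do not know whether pathwise uniqueness holds. We have also used one specific interpretation of the last term in (\ref{conj}). We expect the Riemann sums $\sum|\Delta\gamma|^{3/4}(\Delta t)^{1/2}$ to converge to a constant multiple of $\ell$, but we do not prove it.
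\end{remark}

\section{Model with diffusing particles}\label{fronts}

We finally apply Theorem \ref{main} to the model of \cite{N3}. There, $n$ particles start from the origin of the triangular lattice and perform independent simple random walks for $t$ steps. A site is occupied if it contains a particle. We consider the dense phase
\[
e^{(\log n)^\alpha}\le t\le bn,\qquad\text{with }0<\alpha<1\text{ and }b<\frac{\sqrt3}{2\pi\log2}.
\]
The occupation probability at distance $r$ from the origin is close to
\[
\bar p(r)=1-\exp\Big(-\frac{\sqrt3\,n}{2\pi t}\,e^{-r^2/t}\Big),
\]
and the front follows the circle of radius $r^*=\bar p^{-1}(1/2)=t^{1/2+o(1)}$. The slope there is $a=|\bar p'(r^*)|=r^*\log2/t$. By (F4), $\delta q_\delta$ is regularly varying with index $7/4$. So we can choose $\delta=\delta_n$ with $\delta q_\delta\sim a$, and then $1/\delta=t^{2/7+o(1)}$ is the width of the front.

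Let $z_n$ be the site of the positive real axis nearest to $r^*$. The \emph{front in the upper half-plane} is the exploration path from $z_n$, with the real axis declared occupied to the left of $z_n$ and vacant to its right. We rescale it by $z\mapsto\delta(z-z_n)$.

\begin{corollary}
Fix $R$, and a continuous $\lambda$ with compact support that equals $-\re z$ on $B(0,2R)$. With probability tending to $1$, the rescaled front coincides until it leaves $\BB_R$ with a path that converges in law to the solution of (\ref{eq}). Up to that time, the limit is thus driven by
\[
dW_t=\sqrt6\,dB_t-c_0\,\re\gamma(t)\,d\ell_t .
\]
\end{corollary}

\begin{proof}
Consider the window of radius $2R/\delta$ around $z_n$. A given particle lies in it with probability $O(\delta^{-2}/t)$, which tends to $0$. By the Poisson approximation of \cite[Section 2.2]{N3}, the configuration in the window coincides with high probability with an independent percolation process. By the local limit theorem, its parameters are $\bar p(|z|)+O(t^{-3/4})$ \cite[Section 3]{N3}. The error term is $o(q_\delta)$, since $q_\delta=t^{-3/14+o(1)}$.

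Write $z=z_n+z'/\delta$. Uniformly in the window, $|z|-r^*=(\re z'+o(1))/\delta$ and $\bar p'(|z|)=-a(1+o(1))$. The parameters are therefore $1/2-q_\delta(\re z'+o(1))$. We extend them outside the window using $\lambda$, and apply Theorem \ref{main}(ii).
\end{proof}

\end{document}
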